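\documentclass[a4paper,twoside,11pt]{amsproc}

\usepackage[margin=2cm,a4paper]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{booktabs, enumerate, hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{thm}{section}
\theoremstyle{definition}
\newtheorem*{mydef}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ord}{ord}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title{On non-bipartite Ramanujan graphs of large girth and graphs without even cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
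A $k$-regular graph on $n$ vertices has girth at most about $2\log_{k-1}n$, and greedy methods
reach about $\log_{k-1}n$. The algebraic constructions behind the best published bounds for the
cage problem reach $\frac43\log_{k-1}n$, but they are bipartite. For the non-bipartite Ramanujan
graphs of Lubotzky--Phillips--Sarnak, Margulis and Morgenstern, the classical bound is only
$\frac23\log_{k-1}n$.

We close this gap. For every prime power $q$ we construct infinitely many non-bipartite
$(q+1)$-regular Ramanujan graphs with
\[\text{girth}>\tfrac43\log_q n.\]
To our knowledge these are the first two-sided expanders whose girth exceeds the greedy bound by a
constant factor. The proof shows that all short odd cycles in a Morgenstern graph have the same
trace, so that one cover of bounded degree removes all of them.

A second trace argument, in characteristic two, gives
\[\ex(n,C_{2r})=\Omega\big(n^{1+1/(\lfloor 4r/3\rfloor-1)}\big)\]
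for odd $r\ge3$. This improves the best published exponent for every odd $r\ge 9$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $c(k,g)$ be the least order of a $k$-regular graph of girth $g$, where $k\ge3$. Determining this
number is the \emph{cage problem}; see \cite{EJ} for a survey. For fixed $k$, the Moore bound shows
that $c(k,g)$ is at least of order $(k-1)^{g/2}$, and Erd\H{o}s and Sachs \cite{ES} showed that it is
at most of order $(k-1)^g$. For $g\in\{6,8,12\}$ the generalized polygons meet the Moore bound, and
their regular induced subgraphs give very small graphs of nearby degrees. Bamberg, Bishnoi and Royle
\cite{BBR} found new subgraphs of this kind and used eigenvalues to limit what the method can give.

For large girth there are no polygons to start from, and it is natural to ask for the largest
constant $\rho$ for which there are $k$-regular graphs on $n\to\infty$ vertices with girth at least
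$(\rho-o(1))\log_{k-1}n$. The bounds above say that $1\le\rho\le2$. Random greedy constructions
approach $\rho=1$ \cite{LS}. When $k-1$ is a prime power, the graphs of Lubotzky, Phillips and Sarnak
\cite{LPS}, Margulis \cite{Mar} and Morgenstern \cite{Mor} give $\rho\ge4/3$, and the graphs of
Lazebnik, Ustimenko and Woldar \cite{LUW95,LUW97} give the same constant as $k\to\infty$.

The graphs that give $4/3$ are all bipartite. One can of course create an odd cycle by a local
change, but the result still has an independent set containing nearly half of the vertices, and an
eigenvalue close to $-k$. A question of more substance is whether the greedy bound can be beaten by a
graph which is far from bipartite. The strongest spectral form of this property is that every
eigenvalue other than the single eigenvalue $k$ has absolute value at most $2\sqrt{k-1}$, that is,
the graph is a \emph{non-bipartite Ramanujan graph}. Such graphs are constructed in
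\cite{LPS,Mar,Mor}, and they are the standard explicit examples of graphs with large girth and large
chromatic number. However, the girth bound proved for them is only about $\frac23\log_{k-1}n$, which
is below the greedy bound. We know of no later construction of non-bipartite Ramanujan graphs, or of
any two-sided expanders, with $\rho>1$.

In Section \ref{sec:const} we show that the constant $4/3$ does not need bipartiteness. For every
prime power $q$ and every $m\ge2$, Theorem \ref{thm:main} gives an explicit non-bipartite
$(q+1)$-regular Ramanujan Cayley graph with
\[
\begin{cases}
n=q^{3m}-q^m \text{ vertices and girth at least } 4m+1, & \text{if $q$ is odd,}\\
n=q^2(q^{3m}-q^m) \text{ vertices and girth at least } 4m+3, & \text{if $q$ is even.}
\end{cases}
\]
In both cases the girth exceeds $\frac43\log_qn$, and $q=2$ gives cubic graphs. As a consequence we
obtain explicit graphs of girth at least $g=4m+1$ with chromatic number greater than
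$\frac12n^{2/(3g-3)}$. The classical girth bound gives an exponent of about $1/(3g)$.

Our graphs are covers of Morgenstern's Cayley graphs of $\PSL(2,q^m)$, which we describe using the
twisted polynomials of Cartwright and Steger \cite{CS} (see also \cite{LSV}). The bound on even cycles
is the classical congruence argument of \cite{LPS,Mar,Mor,BB}. The usual way to treat an odd cycle
amounts to traversing it twice, and this is where the factor $2$ is lost. Our new step is to compare
odd closed walks with \emph{each other}. After padding to a common length, the short ones all have the
same trace up to sign. We exhibit two covers which impose incompatible conditions on this trace, so
one of the two has no short odd cycle.

In Section \ref{sec:const2} we use traces for the companion of the cage problem in which only one
length is forbidden. Let $\ex(n,C_{2r})$ be the maximum number of edges in an $n$-vertex graph with no
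cycle of length $2r$. Bondy and Simonovits \cite{BS} proved that $\ex(n,C_{2r})=O(n^{1+1/r})$, and the
generalized polygons show that this is sharp for $r\in\{2,3,5\}$ (see \cite{Ben,Wen}). For odd $r$ the
best published general lower bound is $\Omega(n^{1+2/(3r-3)})$ \cite{LUW95}; see \cite{LW,Liu} for
recent accounts. Terlep and Williford \cite{TW} improved the exponent to $9/8$ for $r=7$. We prove in
Corollary \ref{cor:turan} that
\[\ex(n,C_{2r})\ge\tfrac1{16}\,n^{1+1/d},\qquad d=\lfloor 4r/3\rfloor-1,\]
for odd $r\ge3$ and large $n$. This recovers the known exponents for $r\in\{3,5,7\}$ and improves on
\cite{LUW95} for all larger odd $r$.

\begin{rem}
We do not improve the exponent $3g/4$ in the general upper bound for $c(k,g)$. The first result shows
that this exponent can be attained under a much stronger requirement, and the second that it can be
beaten under a weaker one.
\end{rem}

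\section{Preliminaries}
\label{sec:prelim}

Fix a prime power $q$. Let $\OO=\F_{q^2}[\tau]$ be the ring of twisted polynomials, in which
$\tau c=c^q\tau$ for $c\in\F_{q^2}$. Degrees add under multiplication, so $\OO$ has no zero divisors and
its units are the non-zero constants. The elements
\[z=\tau^2\qquad\text{and}\qquad x=1-z\]
are central. Each $\gamma\in\OO$ is uniquely $A+B\tau$ with $A,B\in\F_{q^2}[z]$. Writing a bar for the
$q$-th power map on coefficients, the reduced trace and norm of $\gamma$ are
\[\Trd\gamma=A+\bar A,\qquad \Nrd\gamma=A\bar A-zB\bar B.\]
Both lie in $\F_q[z]$, the norm is multiplicative, and $\gamma^2-(\Trd\gamma)\gamma+\Nrd\gamma=0$.

Let $K=\F_q(z)$ and $D=\OO\otimes_{\F_q[z]}K$. This is a quaternion division algebra over $K$, ramified
exactly at $z$ and $\infty$, and $\OO$ is a maximal order. A subscript $w$ denotes completion at a place
$w$, and $\A$ denotes the adeles of $K$. We write $v$ for the place $x=0$. We need three standard
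facts.

\begin{enumerate}[P1.]
\item At each finite place $w\ne z$, the ring $\OO_w$ is the ring of $2\times2$ matrices over the
integers of $K_w$, and $\Nrd$ is the determinant. In particular $\OO_v\cong M_2(\F_q[[x]])$, and
$D_v^\times/\langle x\rangle\OO_v^\times$ is the vertex set of the $(q+1)$-regular Bruhat--Tits tree.

\item (Strong approximation \cite[Chapter III, Th\'eor\`eme 4.3]{Vig}.) The group of elements of norm $1$
in $D$ is dense in the restricted product, over all $w\ne v$, of the groups of elements of norm $1$ in
$D_w$.

\item (Jacquet--Langlands and Drinfeld.) Let $U=\prod_wU_w$ be an open subgroup of $D_\A^\times$ such that
$U_v=\OO_v^\times$, $U_w$ is compact for every finite $w$, and $U_\infty$ has finite index in
$D_\infty^\times$. Then $D^\times\backslash D_\A^\times/U$ is finite. Define the Hecke operator on complex
functions on this set by $(T_vF)(y)=\sum_iF(yh_i)$, where $h_iU_v$ are the $q+1$ cosets which make up
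$U_v\,\mathrm{diag}(x,1)\,U_v$. Then every eigenvalue $\lambda$ of $T_v$ satisfies $|\lambda|=q+1$ or
$|\lambda|\le2\sqrt q$.
\end{enumerate}

In P3 the first alternative comes from one-dimensional automorphic representations. Every other
representation that occurs has a central character of finite order and transfers to a cuspidal
representation of $\mathsf{GL}_2$ \cite{JL,BR}, whose component at $v$ is tempered by \cite{Dri}.

\begin{mydef}
For each of the $q+1$ elements $u\in\F_{q^2}$ with $u^{q+1}=1$, put $g_u=1+u\tau$. A \emph{word of length
$\ell$} is a product $g_{u_1}\cdots g_{u_\ell}$. It is \emph{reduced} if $u_{i+1}\ne-u_i$ for all $i$.
\end{mydef}

Note that $\Nrd g_u=g_ug_{-u}=x$. Let $\Lambda$ be the group of units of $\OO[1/x]$ which are congruent to
$1$ modulo $\tau$. It contains $x$ and every $g_u$. The next lemma is known \cite{Mor,CS}, and we include
its short proof.

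\begin{lem}
\label{lem:tree}
We have $\Lambda\cap\OO_v^\times=\{1\}$ and $D_v^\times=\Lambda\OO_v^\times$. Every element of $\Lambda$ is,
in a unique way, a power of $x$ times a reduced word. The $g_u$ can be taken as the elements $h_i$
in \textup{P3}.
\end{lem}

\begin{proof}
If $\gamma\in\Lambda\cap\OO_v^\times$, then $\gamma$ and $\gamma^{-1}$ lie in $\OO[1/x]\cap\OO_v=\OO$. So
$\gamma$ is a constant, and hence $\gamma=1$. It follows that the stabiliser in $\Lambda$ of the base
vertex $o$ of the tree is $\langle x\rangle$.

Each $g_u$ is an integral matrix at $v$ whose determinant is a uniformiser. It therefore lies in
$\OO_v^\times\mathrm{diag}(x,1)\OO_v^\times$, and $g_uo$ is adjacent to $o$. If $g_uo=g_{u'}o$, then
$g_u^{-1}g_{u'}$ is a power of $x$ with norm $1$, so $u=u'$. Thus the $g_uo$ are exactly the neighbours of
$o$. Since $g_ug_{-u}=x$, reduced words correspond to non-backtracking paths from $o$, and each vertex
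is $\gamma o$ for exactly one reduced word $\gamma$. All the assertions follow.
\end{proof}

We can therefore define homomorphisms $\ell\colon\Lambda\to\mathbb Z$ and $b\colon\Lambda\to(\F_{q^2},+)$ by
\[\Nrd\gamma=x^{\ell(\gamma)},\qquad \gamma\equiv1+b(\gamma)\tau\pmod{\tau^2}.\]
For a word $\gamma$, the number $\ell(\gamma)$ is its length. Also $\ell(x)=2$ and $b(x)=0$.

\section{Bounds on traces}
\label{sec:bounds}

The trace of a word is a polynomial of small degree whose first two coefficients are easy to read
off.

\begin{lem}
\label{lem:trace}
If $\gamma$ is a word of length $\ell$, then $\Trd\gamma$ has degree at most $\lfloor\ell/2\rfloor$ in $z$,
and
\[\Trd\gamma\equiv2+\big(b(\gamma)^{q+1}-\ell\big)z\pmod{z^2}.\]
\end{lem}

\begin{proof}
The word $\gamma=A+B\tau$ has degree $\ell$ in $\tau$, so $\deg A\le\lfloor\ell/2\rfloor$. Write
$A\equiv1+cz\pmod{z^2}$ and note that $B(0)=b(\gamma)$. Comparing the coefficients of $z$ in
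$A\bar A-zB\bar B=(1-z)^\ell$ gives $c+c^q-b(\gamma)^{q+1}=-\ell$, and $c+c^q$ is the coefficient of $z$ in
$\Trd\gamma$.
\end{proof}

A congruence to a scalar determines the trace to twice the precision.

\begin{lem}
\label{lem:square}
Let $f,\zeta\in\F_q[z]$ be coprime. Suppose that $\gamma,\gamma'\in\OO$ have the same norm and are both
congruent to $\zeta$ modulo $f\OO$. Then $\Trd\gamma\equiv\Trd\gamma'\pmod{f^2}$.
\end{lem}

\begin{proof}
Since $\gamma-\zeta\in f\OO$, the polynomial $\Nrd(\gamma-\zeta)=\Nrd\gamma-\zeta\Trd\gamma+\zeta^2$ is
divisible by $f^2$. The same holds for $\gamma'$. Subtract, and cancel $\zeta$.
\end{proof}

\section{Constructions of non-bipartite Ramanujan graphs}
\label{sec:const}

Let $m\ge2$, and choose $\sigma\in\F_{q^m}$ such that $\F_q(\sigma^2)=\F_{q^m}$. For example, $\sigma$ can be
a primitive element, as its square then has order at least $(q^m-1)/2>q^{m/2}-1$. Let $f\in\F_q[z]$ be
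the minimal polynomial of $1-\sigma^2$. It has degree $m$, and so it is coprime to $z$ and $x$. We
identify $\F_q[z]/(f)$ with $\F_{q^m}$ so that $x=\sigma^2$, and we use P1 to identify $\OO/f\OO$ with
$M_2(\F_{q^m})$.

We define a finite group $H$ and two homomorphisms $\phi_0,\phi_1\colon\Lambda\to H$. For
$\varepsilon\in\{0,1\}$, put
\begin{align*}
H&=\SL(2,q^m), & \phi_\varepsilon(\gamma)&=\big((-1)^\varepsilon\sigma\big)^{-\ell(\gamma)}\gamma \bmod f,
&&\text{if $q$ is odd,}\\
H&=\SL(2,q^m)\times(\F_{q^2},+), & \phi_\varepsilon(\gamma)&=\big(\sigma^{-\ell(\gamma)}\gamma\bmod f,\
b(\gamma)+\varepsilon\ell(\gamma)\big), &&\text{if $q$ is even.}
\end{align*}
In every case $\phi_\varepsilon(x)=1$, and so $\phi_\varepsilon(g_{-u})=\phi_\varepsilon(g_u)^{-1}$.

\begin{mydef}
$X_\varepsilon$ is the Cayley graph of $H$ in which $h$ is joined to $h\,\phi_\varepsilon(g_u)$ for each of the
$q+1$ values of $u$.
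\end{mydef}

For the moment we allow loops and multiple edges. Closed walks of length $\ell$ at a vertex of
$X_\varepsilon$ correspond to words of length $\ell$ in $\ker\phi_\varepsilon$, and cycles give reduced words.
Projecting $H$ onto $\PSL(2,q^m)$ maps both $X_0$ and $X_1$ onto the same graph. Up to a change of
variable this is Morgenstern's graph, and the covering has degree $2$ or $q^2$.

\begin{lem}
\label{lem:ramanujan}
Both $X_0$ and $X_1$ are non-bipartite Ramanujan graphs.
\end{lem}

\begin{proof}
Write $\phi=\phi_\varepsilon$. We first show that the elements of norm $1$ in $\Lambda$ already map onto $H$.
Let $h\in\SL(2,q^m)$ and $\beta\in\F_{q^2}$. By P1, $h$ lifts to an element of norm $1$ in $\OO_f$. At the
place $z$, there is an $A\in1+z\F_{q^2}[[z]]$ with $A\bar A=1+z\beta^{q+1}$, because the norm of an
unramified extension is surjective on principal units. Then $A+\beta\tau$ has norm $1$. By P2 there is a
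$\gamma\in D$ of norm $1$ which is integral at all finite places other than $v$, and which satisfies
$\gamma\equiv h\pmod f$ and $\gamma\equiv1+\beta\tau\pmod{\tau^2}$. Hence $\gamma\in\Lambda$, and $\phi(\gamma)$
is $h$ or $(h,\beta)$ according to the parity of $q$.

By Lemma \ref{lem:tree}, an element of norm $1$ is a power of $x$ times a word of even length. So every
element of $H$ is the image of a word of even length, and $X_\varepsilon$ is connected. Taking this
element to be $\phi(g_1)^{-1}$ gives a closed walk of odd length, so $X_\varepsilon$ is not bipartite.

Now put $M=2(q^m-1)$ and apply P3 with
\[U_w=\{y\in\OO_w^\times: y\equiv1 \bmod zf\OO_w\}\quad(w\text{ finite}),\qquad
U_\infty=\{y\in D_\infty^\times:\ord_\infty\Nrd y\equiv0\bmod M\}.\]
Suppose that $\delta\in D^\times$ lies in $U_w$ for all $w\ne v$. Then $\delta\in\Lambda$,
$\delta\equiv1\pmod{zf}$ and $M\mid\ell(\delta)$. Therefore $\phi(\delta)=1$.

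Let $F\colon H\to\mathbb C$ be an eigenfunction of $X_\varepsilon$ with eigenvalue $\lambda$. For
$\gamma\in\Lambda$, let $\gamma_v$ be the element of $D_\A^\times$ equal to $\gamma$ at $v$ and to $1$ elsewhere.
Define $\tilde F(D^\times\gamma_vU)=F(\phi(\gamma))$, and let $\tilde F$ be zero on all other double cosets.
This is well defined. Indeed, if $\gamma'_v\in\delta\gamma_vU$ with $\delta\in D^\times$, then
$\delta\in\ker\phi$ by the previous paragraph, and $\gamma'=\delta\gamma$ because
$\Lambda\cap\OO_v^\times=\{1\}$.

By Lemma \ref{lem:tree}, the union of the double cosets $D^\times\gamma_vU$ is $D^\times D_v^\times U$. This set
and its complement are stable under right multiplication by $D_v^\times$. Taking the $h_i$ to be the
$g_u$, we get $T_v\tilde F=\lambda\tilde F$. Since $\tilde F\ne0$ and $\lambda$ is real, P3 gives
$\lambda=\pm(q+1)$ or $|\lambda|\le2\sqrt q$. As $X_\varepsilon$ is connected and not bipartite, $q+1$ is a
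simple eigenvalue and $-(q+1)$ is not an eigenvalue.
\end{proof}

Neither graph has short even cycles.

\begin{lem}
\label{lem:even}
Let $\gamma\in\ker\phi_\varepsilon$ be a reduced word of length $2t>0$. Then $t\ge2m+1$, and if $q$ is even
then $t\ge2m+2$.
\end{lem}

\begin{proof}
The words $\gamma$ and $x^t=(g_1g_{-1})^t$ both have length $2t$, and $\gamma\equiv\sigma^{2t}=x^t\pmod f$. Put
$P=\Trd\gamma-2x^t$. By Lemma \ref{lem:square}, $f^2$ divides $P$. By Lemma \ref{lem:trace}, $\deg P\le t$
and $z$ divides $P$. If $q$ is even, then $b(\gamma)=0=b(x^t)$, and the same lemma shows that $z^2$ divides
$P$.

It remains to check that $P\ne0$. If $P=0$, then
$(\gamma-x^t)^2=\gamma^2-(\Trd\gamma)\gamma+\Nrd\gamma=0$. So $\gamma=x^t$, contrary to
Lemma \ref{lem:tree}.
\end{proof}

The following lemma is the key step.

\begin{lem}
\label{lem:odd}
Let $L=4m-1$ if $q$ is odd, and let $L=4m+1$ if $q$ is even. At least one of $X_0$ and $X_1$ has no closed
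walk of odd length at most $L$.
\end{lem}

\begin{proof}
Suppose that both graphs have such a walk. By going back and forth along an edge we can lengthen
both walks to length exactly $L$. This gives words $\gamma_0\in\ker\phi_0$ and $\gamma_1\in\ker\phi_1$ of
length $L$, both of norm $x^L$.

Let $q$ be odd. Then $\gamma_0$ and $-\gamma_1$ are both congruent to $\sigma^L$ modulo $f$. By
Lemma \ref{lem:square}, the polynomial $\Trd\gamma_0+\Trd\gamma_1$ is divisible by $f^2$. By
Lemma \ref{lem:trace} it has degree at most $2m-1$, so it is zero. But the same lemma shows that its
constant term is $4\ne0$.

Let $q$ be even. Then $\gamma_0$ and $\gamma_1$ are both congruent to $\sigma^L$ modulo $f$, and since $L$ is
odd we have $b(\gamma_0)=0$ and $b(\gamma_1)=1$. By Lemmas \ref{lem:trace} and \ref{lem:square}, the
polynomial $\Trd\gamma_1-\Trd\gamma_0$ is divisible by $zf^2$ and has degree at most $2m$, so it is zero.
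But by Lemma \ref{lem:trace} its coefficient of $z$ is $b(\gamma_1)^{q+1}-b(\gamma_0)^{q+1}=1$.
\end{proof}

We can now state our main result.

\begin{thm}
\label{thm:main}
Let $q$ be a prime power and let $m\ge2$. There is a simple non-bipartite $(q+1)$-regular Ramanujan
Cayley graph whose order $n$ and girth $g$ satisfy
\[
\begin{cases}
n=q^{3m}-q^m\ \text{ and }\ g\ge4m+1, & \text{if $q$ is odd;}\\
n=q^2(q^{3m}-q^m)\ \text{ and }\ g\ge4m+3, & \text{if $q$ is even.}
\end{cases}
\]
In particular, $g>\frac43\log_qn$.
\end{thm}

\begin{proof}
Take the graph $X_\varepsilon$ given by Lemma \ref{lem:odd}. Its odd cycles have length at least $L+2$, and
by Lemma \ref{lem:even} its even cycles have length at least $L+3$. These bounds also exclude loops and
multiple edges. It is a non-bipartite Ramanujan graph by Lemma \ref{lem:ramanujan}, and its order is
$|H|$. Finally, $\frac43\log_qn$ is less than $4m$ when $q$ is odd, and less than $4m+\frac83$ when $q$ is
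even.
\end{proof}

\begin{rem}
The right value of $\varepsilon$ can be found without looking at the graphs. Choose $\zeta\in\F_q[z]$
representing $\sigma^L$. By the proof of Lemma \ref{lem:square}, a word of length $L$ in $\ker\phi_0$ has
trace $\zeta+x^L/\zeta$ modulo $f^2$. If $q$ is odd, let $a$ be the representative of this residue with
degree less than $2m$, and take $\varepsilon=1$ if and only if $a(0)=2$. If $q$ is even, let $a$ be the
representative with degree at most $2m$ and $a(0)=0$, and take $\varepsilon=1$ if and only if the
coefficient of $z$ in $a$ is $1$.
\end{rem}

\begin{cor}
\label{cor:chromatic}
Let $g=4m+1$ with $m\ge2$. For every odd prime power $q$, there is an explicit graph on $n=q^{3m}-q^m$
vertices with girth at least $g$, independence number less than $2n^{1-2/(3g-3)}$, and chromatic number
greater than $\frac12n^{2/(3g-3)}$.
\end{cor}

\begin{proof}
By the Hoffman--Delsarte bound, an independent set in the graph of Theorem \ref{thm:main} has size at
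most $2\sqrt q\,n/(q+1+2\sqrt q)<2n/\sqrt q$. Moreover $\sqrt q>n^{1/(6m)}$ and $6m=(3g-3)/2$.
\end{proof}

Other degrees are reached by passing to regular subgraphs.

\begin{cor}
\label{cor:degrees}
For every sufficiently large $k$ and every $m\ge2$, there is a connected $k$-regular graph of girth at
least $4m+1$, on at most $(k+2k^{0.525})^{3m}$ vertices, all of whose eigenvalues other than $k$ have
absolute value at most $3k^{0.525}$.
\end{cor}

\begin{proof}
By \cite{BHP} there is an odd prime $q$ with $k\le q\le k+2k^{0.525}$. Put $j=q+1-k$. Deleting an
$i$-regular spanning subgraph with $i\le j$ from the graph of Theorem \ref{thm:main} leaves an adjacency
matrix whose norm on the vectors of sum zero is at most $2\sqrt q+j\le3k^{0.525}<k$. So the remaining
graph is connected and has the required eigenvalues.

It remains to find such a subgraph with $i=j$. First delete $\lfloor j/2\rfloor$ pairs of mutually inverse
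generators. What is left is a connected Cayley graph of even order, and so it has a perfect matching
\cite[Theorem 3.5.1]{GR}. If $j$ is odd, delete this matching too.
\end{proof}

\section{Constructions without cycles of a given even length}
\label{sec:const2}

In this section we again make cycles impossible by controlling a trace, but we now need only one of
its coefficients. We use coset graphs of $\SL_2$ over a truncated polynomial ring. They are relatives
of the graphs $D(k,q)$ of \cite{LUW95}, whose origin in the root system $\tilde A_1$ is explained by
Woldar \cite{Wol}. The trace below also appears, as a family of polynomials in the parameters of a walk,
in the work of Zhang, Meng, Cheng, Tang and Ji \cite{ZMCTJ}. They use it in characteristic two to
\emph{find} cycles in $D(k,q)$.

\begin{thm}
\label{thm:even}
Let $q$ be a power of $2$, let $r\ge3$ be odd, and put $d=\lfloor4r/3\rfloor-1$. There is a simple
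$q$-regular bipartite graph on $2q^d$ vertices which has no cycle of length $2j$ for any odd $j\le r$.
\end{thm}

\begin{proof}
Let $R=\F_q[s]/(s^{r+1})$ and $h=\lfloor r/3\rfloor$. Writing matrices as
$\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$, define the following subsets of
$\SL(2,R)$:
\begin{align*}
G&=\{\alpha\in1+sR,\ \ \gamma\in sR\},&
N&=\{\alpha\in1+s^{h+1}R,\ \ \beta\in sR,\ \ \gamma\in s^rR\}.
\end{align*}
Both are subgroups; for $N$ this uses $sR\cdot s^rR=0$. In each of them $\delta$ is determined by the other
entries, so $|G|=q^{3r+1}$ and $|N|=q^{2r-h+1}$. Hence $N$ has index $q^{r+h}=q^{d+1}$ in $G$. Let $E$ and $F$ be
the subgroups of $G$ consisting of the matrices
\[e(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\qquad\text{and}\qquad
f(\eta)=\begin{pmatrix}1&0\\ \eta s&1\end{pmatrix}\qquad(\xi,\eta\in\F_q),\]
respectively. Our graph has one edge for each coset $Ny$ with $y\in G$. This edge joins the vertices
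$NyE$ and $NyF$, which lie in opposite sides of the bipartition.

The constant term of $\beta$ and the coefficient of $s$ in $\gamma$ define a homomorphism $G\to\F_q^2$. It is
trivial on $N$ and injective on both $E$ and $F$. So no conjugate of $N$ meets $E$ or $F$ non-trivially,
and every vertex lies on exactly $q$ edges. Each side therefore has $q^d$ vertices.

Suppose that there is a cycle of length $2j$ with $j\le r$ odd, where $j=1$ means a pair of parallel
edges. Consecutive edges of the cycle are distinct, and they share a vertex in the two sides
alternately. Hence some product
\[w=e(\xi_1)f(\eta_1)\cdots e(\xi_j)f(\eta_j),\qquad\text{with all }\xi_i,\eta_i\ne0,\]
is conjugate to an element of $N$. Now
\[e(\xi)f(\eta)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix}+s\eta\begin{pmatrix}\xi&0\\1&0\end{pmatrix},\]
so the coefficient of $s^j$ in the trace of $w$ is $\prod_i\xi_i\eta_i\ne0$.

On the other hand, an element of $N$ has $\beta\gamma=0$, and so $\delta=\alpha^{-1}$. Write $\alpha=1+\nu$. Then
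$\nu^3=0$, because $3(h+1)\ge r+1$. In characteristic two the trace of this element is
\[\alpha+\alpha^{-1}=\frac{\nu^2}{1+\nu}=\nu^2,\]
which involves only even powers of $s$. As $j$ is odd, this is a contradiction.
\end{proof}

\begin{cor}
\label{cor:turan}
Let $r\ge3$ be odd and let $d=\lfloor4r/3\rfloor-1$. For $n\ge2^{d+1}$ we have
$\ex(n,C_{2r})\ge\frac1{16}n^{1+1/d}$.
\end{cor}

\begin{proof}
Let $q$ be the largest power of $2$ with $2q^d\le n$, so that $q>\frac12(n/2)^{1/d}\ge\frac14n^{1/d}$. Disjoint
copies of the graph in Theorem \ref{thm:even} cover at least half of the $n$ vertices, and so they have
at least $nq/4$ edges.
\end{proof}

The first few values of $d$ in bounds of the form $\Omega(n^{1+1/d})$ are as follows.

\begin{center}
\begin{tabular}{lccccccc}
\toprule
Forbidden cycle & $C_6$ & $C_{10}$ & $C_{14}$ & $C_{18}$ & $C_{22}$ & $C_{26}$ & $C_{30}$\\
\midrule
From \cite{Ben,TW,LUW95} & $3$ & $5$ & $8$ & $12$ & $15$ & $18$ & $21$\\
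Corollary \ref{cor:turan} & $3$ & $5$ & $8$ & $11$ & $13$ & $16$ & $19$\\
\bottomrule
\end{tabular}
\end{center}

\section{Concluding remarks}

Theorem \ref{thm:main} doubles the classical girth bound for non-bipartite Ramanujan graphs in every
degree $q+1$. Since $c(k,g)$ increases with $g$ \cite{FHR}, it also gives
$c(q+1,4m+1)\le q^{3m}-q^m$ for odd $q$. We have not determined the girth of Morgenstern's
non-bipartite graphs themselves. Our proof only shows that their odd cycles of length less than $4m$,
if there are any, disappear in a cover of bounded degree.

Theorem \ref{thm:even} does not give a new bound for cages, because it does not exclude cycles whose
length is divisible by $4$. For the same reason it says nothing about $C_8$, the first even cycle for
which the order of the Tur\'an number is unknown.

The argument of Lemma \ref{lem:odd} stops at length about $4m$, where the congruence modulo $f^2$ no
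longer determines the trace. Going further seems to need a different idea, and we ask the following.

\begin{quote}
\textbf{Open problem}: Are there $k\ge3$, $\rho>4/3$ and infinitely many non-bipartite $k$-regular
Ramanujan graphs with girth at least $\rho\log_{k-1}n$?
\end{quote}

\end{document}
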